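# Directed polymer on a cylinder at two temperatures: overlap, temperature susceptibility and the Fisher–Huse exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fisher and Huse predicted that the energy of a directed polymer of length $T$ in dimension $1+1$ fluctuates like $T^{1/2}$, much more than its free energy, and that a change of temperature of order $T^{-1/6}$ is therefore enough to reorganize the polymer. We obtain these exponents for the continuum directed polymer on a cylinder of circumference $L$ and length $T\ge L^{3/2}$. The two-temperature overlap vanishes as soon as $|\beta-\beta'|\gg L^{-1/4}$, which is $T^{-1/6}$ when $T=L^{3/2}$. The temperature susceptibility is of order $L^{1/2}$ up to a logarithmic factor, and the two free energies are asymptotically perfectly correlated when $|\beta-\beta'|\ll L^{-1/4}(\log L)^{-1/2}$.

## 1. Introduction and results

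### 1.1 Motivations

A disordered system is chaotic in temperature when a small change of temperature, with the disorder held fixed, completely changes its typical configurations [BM]. Two quantities measure this effect. One is the overlap between configurations sampled at two temperatures. The other is the correlation between the two free energies [FH], whose curvature on the diagonal is the temperature susceptibility [SB].

Bonnefont, Pain and Zindy [BPZ] studied both for branching Brownian motion, which is a directed polymer on a tree. In its frozen phase there is no chaos: the overlap stays positive and the susceptibility is finite. Chaos does hold for generic mixed spin glasses [P] and for the Sherrington–Kirkpatrick model [AL].

The correlation of free energies was introduced by Fisher and Huse [FH] for polymers in finite dimension, with a quantitative prediction. In dimension $1+1$ the free energy fluctuates like $T^{1/3}$. The energy is a sum of local contributions along the path, and should fluctuate like $T^{1/2}$. Changing the inverse temperature by $\delta$ should then matter exactly when $\delta T^{1/2}\gg T^{1/3}$. Sales and Yoshino [SY] supported this picture by renormalization arguments and simulations.

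For perturbations of the *disorder*, Chatterjee [C] showed that small fluctuations of the free energy force chaos, and Ganguly and Hammond [GH] located the transition in Brownian last passage percolation. These arguments use the Ornstein–Uhlenbeck semigroup and do not apply to a change of temperature, which brings in no new randomness. To our knowledge, the closest rigorous result is that of Ganguly, Ginsburg and Nam [GGN], who show that the free energies of the continuum polymer on the line decouple when $1\ll\beta\ll\beta'$. We know of no earlier proof of the exponent $1/2$ for the energy, or of chaos at the scale $T^{-1/6}$.

### 1.2 Definitions and some results

Let $\mathbb T=\mathbb R/L\mathbb Z$, with distance $d$. Let $\xi$ be a space-time white noise on $\mathbb R\times\mathbb T$, extended periodically in space, and let $\mathsf p_t$ be the heat kernel on $\mathbb R$. For $s<t$ and $x,y\in\mathbb R$, write
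$$Z_\beta(s,x;t,y)=\mathsf p_{t-s}(y-x)\,\bar Z_\beta(s,x;t,y)$$
for the fundamental solution of $\partial_tZ=\frac12\Delta Z+\beta Z\xi$.

We use stationary boundary conditions. Let $B,\tilde B$ be standard Brownian bridges on $\mathbb T$, shifted to have spatial mean zero, independent of each other and of $\xi$. Set
$$Z_\beta(t,y)=\int_{\mathbb R} e^{\beta B(x)}Z_\beta(0,x;t,y)\,dx,\qquad \tilde Z_\beta(t,x)=\int_{\mathbb R} Z_\beta(t,x;T,y)e^{\beta\tilde B(y)}\,dy .$$
The *free energy* is
$$F_\beta=\log\int_{\mathbb T}Z_\beta(t,x)\tilde Z_\beta(t,x)\,dx,$$
which does not depend on $t$. Its derivative $\partial_\beta F_\beta$ is the (renormalized) *energy*.

The *polymer measure* $G_\beta$ [AKQ] is a measure on real paths $(\pi_t)_{t\le T}$, taken modulo translations by $L\mathbb Z$. The density of $(\pi_{t_0},\dots,\pi_{t_n})$, for $0=t_0<\dots<t_n=T$, is
$$e^{-F_\beta}\,e^{\beta B(x_0)}\prod_{i=1}^nZ_\beta(t_{i-1},x_{i-1};t_i,x_i)\,e^{\beta\tilde B(x_n)}.$$
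The density of $\pi_t$ on $\mathbb T$ is $p_\beta(t,x)=e^{-F_\beta}Z_\beta(t,x)\tilde Z_\beta(t,x)$.

All temperatures share the same $(\xi,B,\tilde B)$. The *overlap* at range $r$ is
$$Q_r(\beta,\beta')=\frac1T\int_0^TG_\beta\otimes G_{\beta'}\big(d(\pi_t,\pi'_t)\le r\big)\,dt .$$
Let $\mathbf C(\beta,\beta')$ be the correlation coefficient of $F_\beta$ and $F_{\beta'}$. As in [BPZ], the *susceptibility* is defined by
$$\mathbf C(\beta,\beta+h)=1-\kappa(\beta)h^2+o(h^2),\qquad h\to0.$$

**Notation.** Throughout, $L\ge4$ and $T\ge L^{3/2}$. The inverse temperatures lie in a fixed interval $[\beta_0^{-1},\beta_0]$, and $\delta=|\beta-\beta'|$. Constants $c,C>0$ depend only on $\beta_0$ unless stated otherwise. We write $\|\cdot\|_q$ for the $L^q(\mathbb P)$ norm.

It follows from [DGK] that $\operatorname{Var}F_\beta\asymp TL^{-1/2}$; see Lemma 2.1. The choice $T=L^{3/2}$ makes the cylinder as wide as the natural transversal range of the polymer, and gives the KPZ variance $T^{2/3}$.

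### 1.3 Main results

**Two-temperature overlap.** At a single temperature the polymer is localized: $\mathbb E\,Q_1(\beta,\beta)\ge c$, by Lemma 2.3. The overlap is lost beyond the predicted scale.

**Theorem 1.1.** *For every $r,\eta>0$ there is a constant $C(r,\eta)$ such that, for all $\beta\ne\beta'$,*
$$\mathbb E\,Q_r(\beta,\beta')\le\eta+\frac{C(r,\eta)}{|\beta-\beta'|\,L^{1/4}} .$$
*In particular, $\mathbb E\,Q_r(\beta,\beta')\to0$ whenever $|\beta-\beta'|L^{1/4}\to\infty$.*

**Temperature susceptibility.** The second theorem gives the order of the energy fluctuations, and shows that the free energy feels nothing below the same scale.

**Theorem 1.2.** *We have*
$$cT\le\operatorname{Var}(\partial_\beta F_\beta)\le CT\log L,\qquad c\sqrt L\le\kappa(\beta)\le C\sqrt L\,\log L,$$
*and*
$$1-\mathbf C(\beta,\beta')\le C\,|\beta-\beta'|^2\sqrt L\,\log L .$$

For $T=L^{3/2}$, the energy has fluctuations $T^{1/2+o(1)}$, the susceptibility is $T^{1/3+o(1)}$, and both theorems have their threshold at $|\beta-\beta'|=T^{-1/6+o(1)}$. These are the exponents of Fisher and Huse.

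The two sides of the threshold are detected here by different observables. We do not prove the following complementary statements.

**Open question 1.3.** Does the overlap stay positive when $\delta\ll L^{-1/4}$? Does $\mathbf C(\beta,\beta')$ tend to $0$ when $\delta\gg L^{-1/4}$?

**Open question 1.4.** Can the factor $\log L$ be removed? Do the theorems hold for the point-to-point polymer on the line?

**Ideas of the proofs.** For Theorem 1.1 we build perturbations of the noise that are exactly invisible at inverse temperature $\beta$, but change $F_{\beta'}$ by about $\beta'-\beta$ for each unit of time that the two polymers spend together. Gaussian integration by parts then bounds $\delta TQ_r$ by $(T\operatorname{Var}F_{\beta'})^{1/2}$. This gives a rigorous form to the idea of [SY] that a change of temperature acts like a perturbation of the potential.

For the upper bound in Theorem 1.2 we derive a virial-type identity. It expresses the energy through the free energy and a quadratic functional of a Gaussian field that is independent of the polymer density. That functional is controlled by the forward–backward martingale method of [KV, GJ].

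### 1.4 Organization of the paper

Section 2 collects known facts and local estimates. Section 3 treats the overlap and Section 4 the susceptibility. Two technical lemmas are proved in the appendix.

## 2. Preliminaries

### 2.1 Known facts

We write $D$ for the Malliavin derivative in $\xi$ and $\mathbf I$ for its adjoint, the Skorokhod integral [N]. We use
$$D_{u,a}Z_\beta(s,x;t,y)=\beta\sum_{n\in\mathbb Z}Z_\beta(s,x;u,a+nL)\,Z_\beta(u,a+nL;t,y),\qquad DF_\beta=\beta p_\beta .$$
Put $g=\beta^{-1}\log Z_\beta(t,x)$ and $\tilde g=\beta^{-1}\log\tilde Z_\beta(t,x)$. For a function $u$ on $\mathbb T$, let $u_N$ be its projection on the frequencies $k\in\frac{2\pi}L\mathbb Z$ with $|k|\le N$.

**(F1) Kernels.** The following hold uniformly in $L\ge1$, $0<t-s\le2$ and $x,y\in\mathbb R$, for every $q<\infty$ and for $\gamma$ in a bounded subset of $\mathbb C$.

- $\bar Z_\gamma(s,x;t,y)$ is entire in $\gamma$. It is bounded in $L^q$, as are its derivatives in $\gamma$, and $\|\bar Z_\gamma-1\|_q\le C(t-s)^{1/4}$.
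- For real $\gamma$, $\|1/\bar Z_\gamma\|_q\le C$.
- The law of the field $\bar Z_\gamma$ is invariant under translations and shears $(t,x)\mapsto(t,x+vt)$.
- For $t-s\ge1/2$ and bounded $|x-y|$, it is Hölder continuous in $L^q$, with exponents $1/4$ in space and $1/8$ in time.

These are the standard chaos-expansion estimates [AKQ, AJRS] and the negative moment bound [MF, HL]. Periodicity only replaces the intersection local time of two bridges by its periodization, whose exponential moments are bounded uniformly in $L\ge1$. The $L^2$ bounds also hold in $\mathbb D^{1,2}$, since that norm at $\gamma$ is at most the $L^2$ norm at $2\gamma$.

**(F2) Stationarity** [BG, FQ]. For each $t$, the fields $g(t,\cdot)$ and $\tilde g(t,\cdot)$ are independent and, up to additive constants, distributed as $B$.

**(F3) Two Brownian functionals.** Let $\rho_\beta=e^{\beta(B+\tilde B)}/\int_{\mathbb T} e^{\beta(B+\tilde B)}$. Then
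$$\mathbb E\int_{\mathbb T}\rho_\beta^2=\frac{\beta^2}6+\frac1L,\qquad\qquad \mathbb E\int_{\mathbb T}\mathbb E[\rho_\beta\mid B]^2\asymp L^{-1/2}.$$
The first is the classical formula behind the growth rate on the cylinder [BD, GK]. The second is the estimate of the diffusion constant in [DGK], combined with Brownian scaling.

**(F4) Equation and time reversal** [GJ, GP]. When tested against a trigonometric polynomial and integrated in time,
$$\partial_tg=\tfrac12\Delta g+\tfrac\beta2\lim_{N'\to\infty}\big((\nabla g_{N'})^2-c_{N'}\big)+\xi .$$
Here $c_{N'}$ is deterministic, and the limit holds in $L^q(\mathbb P;C^{2/3}[0,T])$ for all $q$. On the nonzero frequencies,
$$\check\xi=-\xi-\Delta g$$
is a white noise in the backward filtration $\sigma(\tilde B;\ \nabla g(s),\,s\ge t)$. The same statements hold for $\tilde g$ with time reversed. In particular $\hat\xi=-\xi-\Delta\tilde g$ is a white noise in the forward filtration $\sigma(B;\ \nabla\tilde g(s),\,s\le t)$.

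The pair $(\nabla g,\nabla\tilde g)$ is adapted to both filtrations, because the equation determines the nonzero frequencies of $\xi$ from either field.

### 2.2 Mean and variance of the free energy

**Lemma 2.1.** *We have $\operatorname{Var}F_\beta\asymp TL^{-1/2}$ and*
$$\partial_\beta F_\beta=\mathbf I(p_\beta)-\beta\int_0^T\!\!\int_{\mathbb T}p_\beta^2+G_\beta\big[B(\pi_0)+\tilde B(\pi_T)\big].\tag{2.1}$$
*Moreover, $|\partial_\beta^2\,\mathbb EF_\beta|\le CT$ on $[0,\beta_0]$.*

*Proof.* By the Clark–Ocone formula and (F2), the noise contributes $\beta^2T\,\mathbb E\int\mathbb E[\rho_\beta|B]^2$ to the variance of $\mathbb E[F_\beta\mid B,\xi]$. By the Gaussian Poincaré inequality, $B$ and $\tilde B$ contribute at most $CL\le CTL^{-1/2}$ more to $\operatorname{Var}F_\beta$. Now use (F3).

For fixed boundary weights, the $n$-th chaos of $e^{F_\beta}$ is proportional to $\beta^n$. So $\beta\partial_\beta$ acts on $e^{F_\beta}$ as the number operator $\mathbf ID$, and acts on $F_\beta$ as $\mathbf I(DF_\beta)-\|DF_\beta\|^2$. Differentiating the boundary weights as well gives (2.1).

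Taking expectations,
$$\partial_\beta\mathbb EF_\beta=-T(\beta^3/6+\beta/L)+\psi'(\beta),\qquad\psi(\beta)=\mathbb E\log\int_{\mathbb T} e^{\beta(B+\tilde B)}.$$
Finally, $0\le\psi''\le\mathbb E\sup|B+\tilde B|^2\le CL$. ∎

### 2.3 The polymer in a slab

Let $I\subset[0,T]$ be an interval of length at most $2$. Let $\mathcal O$ be the $\sigma$-field generated by $B$, $\tilde B$ and the noise outside $I$. Let $\bar G_\beta$ be the polymer measure obtained by setting $\xi=0$ on $I$. It is $\mathcal O$-measurable, and under it the path on $I$ is a Brownian bridge given its endpoints.

**Lemma 2.2.** *Fix at most four times in $I$, and let $Y\ge0$ be a random function of the positions at these times. Then*
$$\mathbb E\big[G_\beta[Y]\,\big|\,\mathcal O\big]\le C\,\bar G_\beta\big[\mathbb E[Y^2|\mathcal O]^{1/2}\big].$$
*If $Y$ is $\mathcal O$-measurable, the left side is also at least $c\,\bar G_\beta[Y]$. The same bounds hold for the conditional laws of $G_\beta$ given one position, for $G_\beta\otimes G_{\beta'}$, and for the law obtained by sampling one position from $G_{\beta'}$ and the earlier ones from the conditional law of $G_\beta$.*

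*Proof.* Add the endpoints of $I$ to the list of times. The density of $G_\beta$ with respect to $\bar G_\beta$ is then a product of factors $\bar Z_\beta$, divided by its $\bar G_\beta$-average. By (F1) and Jensen's inequality, its conditional moments of all positive and negative orders are bounded, uniformly in the positions. This property passes to marginals, ratios and products. Both bounds follow by Cauchy–Schwarz. ∎

Define the set of regular points
$$\mathcal R_A(t)=\{y:\ |g(t,y')-g(t,y)|\le A(1+|y'-y|)\ \text{ for all }y'\in\mathbb R\}.$$

**Lemma 2.3.** *Uniformly in $L$, $T$, $t$ and $\beta$,*
$$\lim_{A\to\infty}\mathbb E\,G_\beta\big(\pi_t\notin\mathcal R_A(t)\big)=0,\qquad\mathbb E\,G_\beta^{\otimes2}\big(d(\pi_t,\pi'_t)\le1\big)\ge c.$$

*Proof.* By translation invariance, the increments of $g$ and $\tilde g$ seen from $\pi_t$ have the law they have under $\mathbb P^*=L\,p_\beta(t,0)\,\mathbb P$.

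Tilting $\mathbb P$ by $e^{\lambda(g(x)-g(x'))}$ shifts $g$ by a function of oscillation at most $|\lambda||x-x'|$. This multiplies $p_\beta(t,0)$ by at most $e^{\beta|\lambda||x-x'|}$. Hence
$$\mathbb E^*e^{\lambda(g(x)-g(x'))}\le\exp\big((\lambda^2/2+\beta|\lambda|)\,|x-x'|\big),$$
and likewise for $\tilde g$. Chaining on each unit interval and a union bound give the first claim.

For the second, write $p_\beta(t,x)=Y(x)\int_{x-1}^{x+1}p_\beta(t,\cdot)$. The same estimate and Jensen's inequality give $\mathbb E^*Y(0)^2\le C$. By (F3) and Cauchy–Schwarz,
$$\beta^2/6\le\mathbb E\int p_\beta^2\le C\big(\mathbb E\,G_\beta^{\otimes2}(d(\pi_t,\pi_t')\le1)\big)^{1/2}.\qquad∎$$

For $s<t$, the law of $\pi_s$ given $\pi_t=x$ is
$$K^\beta_{t\to s}(x,dy)=\frac{Z_\beta(s,y)Z_\beta(s,y;t,x)}{Z_\beta(t,x)}\,dy .$$
Let $H$ denote relative entropy.

**Lemma 2.4.** *For a partition $0=t_0<\dots<t_n=T$ of mesh at most $2$,*
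$$\sum_i\mathbb E\int_{\mathbb T}p_{\beta'}(t_i,x)\,H\big(K^{\beta'}_{t_i\to t_{i-1}}(x,\cdot)\,\big|\,K^{\beta}_{t_i\to t_{i-1}}(x,\cdot)\big)\,dx\le C\delta^2n,$$
$$\sum_i\mathbb E\,G_{\beta'}\big[(\pi_{t_i}-\pi_{t_{i-1}})^2\big]\le Cn .$$

*Proof.* Put $\ell_\gamma=\gamma B(\pi_0)+\gamma\tilde B(\pi_T)+\sum_i\log\bar Z_\gamma(t_{i-1},\pi_{t_{i-1}};t_i,\pi_{t_i})$. Then $\partial_\gamma F_\gamma=G_\gamma[\partial_\gamma\ell_\gamma]$. So the relative entropy of the law of $(\pi_{t_i})_i$ at $\beta'$ with respect to its law at $\beta$ equals
$$\big(F_\beta-F_{\beta'}-(\beta-\beta')\partial F_{\beta'}\big)-G_{\beta'}\big[\ell_\beta-\ell_{\beta'}-(\beta-\beta')\partial\ell_{\beta'}\big].$$
The first bracket has mean at most $C\delta^2T\le C\delta^2n$, by Lemma 2.1. The second has mean $O(\delta^2n)$, by Taylor's formula, (F1), and Lemma 2.2 applied in each interval.

The chain rule for entropy, run backward in time, gives the first bound. The computation is also valid for $\beta=0$, where the increments are independent Gaussians. The entropy inequality then gives the second bound. ∎

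## 3. Overlap at two temperatures

Theorem 1.1 and the lower bounds in Theorem 1.2 come from the following statement.

**Proposition 3.1.** *There is $c>0$ with the following property. Let $r,\eta>0$ and $s\in[0,2)$, and put $t_k=s+2k$ for those $k\ge0$ with $t_k+2\le T$. There is a centred random variable $M$, which does not depend on $\beta'$, such that*
$$\mathbb EM^2\le C(r,\eta)\,T,\qquad\mathbb E[MF_\beta]=0,$$
*and, for all $\beta'\neq\beta$,*
$$\frac{\mathbb E[MF_{\beta'}]}{\beta'-\beta}\ \ge\ c\sum_k\mathbb E\,G_\beta\otimes G_{\beta'}\big(d(\pi_{t_k},\pi'_{t_k})\le r\big)-\eta T .$$

*Proof of Theorem 1.1.* By Cauchy–Schwarz and Lemma 2.1, the left side is at most $C(r,\eta)\,T/(\delta L^{1/4})$. Integrate over $s\in[0,2)$. The remaining times $[T-2,T]$ contribute at most $2/T\le C/(\delta L^{1/4})$ to $Q_r$. Since $\eta$ is arbitrary, the theorem follows. ∎

### 3.1 A local thermometer

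We work in one slab $[t_k,t_k+2]$ and shift time so that it becomes $[-1,1]$. Fix $\phi\in C_c^\infty(-1,1)$ with $\int\phi=0$ and $\int_0^1\!\int\phi(a)\mathsf p_s(a)\,da\,ds=1$. For $\varepsilon\le1/2$, set
$$\varphi(s,a)=\varepsilon^{-2}\phi(a/\varepsilon)\mathbf 1_{[-\varepsilon^2,0]}(s),\qquad\zeta(z)=\iint\varphi(s,a-z)\,\xi(ds,da).$$
The field $\zeta$ oscillates rapidly, and its average under a polymer reads off the inverse temperature of that polymer.

To state this, fix $t\in[1/2,1]$ and $x,y\in\mathbb R$. Let $\langle\cdot\rangle_\gamma$ be the polymer bridge from $(-1,y)$ to $(t,x)$ at inverse temperature $\gamma$. Let $\mathsf b$ be the density at time $0$ of the Brownian bridge with the same endpoints.

**Lemma 3.2.** *Let $w:\mathbb T\to[0,1]$ be deterministic and $1$-Lipschitz, and put*
$$e_\gamma(y,x)=\big\langle w(\pi_0)(\zeta(\pi_0)-\gamma)\big\rangle_\gamma .$$
*Then, for $\gamma\in[0,\beta_0]$,*
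$$\|e_\gamma\|_4+\|\partial_\gamma e_\gamma\|_4\le C\,\mathsf r(y,x),\qquad\mathsf r(y,x)=\varepsilon^{1/4}+\int\mathsf b(z)w(z)\,(1\wedge\varepsilon|z-y|)\,dz .$$

The proof is in Appendix A.

### 3.2 Proof of Proposition 3.1

Primes denote objects at inverse temperature $\beta'$, and $\mathcal O,\bar G,\bar G'$ refer to the current slab. We choose three parameters in this order: $A\ge1$ large, $\varepsilon$ small and $\tau<1/2$ small. Constants $C_1$ may depend on $A$, and constants $C_2$ on $A$ and $\varepsilon$.

**Step 1: construction.** Define
$$w(z)=\bar G\Big[\mathbf 1_{\{\pi_{-1}\in\mathcal R_A(-1)\}}\big(1-d(\pi_{-1},z)/A\big)_+\Big],\qquad f=w\,(\zeta-\beta).$$
The function $w$ is $\mathcal O$-measurable and $1$-Lipschitz, takes values in $[0,1]$, and satisfies $\int_{\mathbb T}w\le A$.

Write $K_t=K^\beta_{t\to0}$ and $\theta=\tau^{-1}\mathbf 1_{[0,\tau]}-2\cdot\mathbf 1_{[1/2,1]}$, so that $\int\theta=0$. Set
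$$V(t,x)=\theta(t)\,K_tf(x),\qquad M_k=\int_0^1\!\!\int_{\mathbb T}V\,d\xi,\qquad M=\sum_kM_k .$$
Given $\mathcal O$, the process $V$ is adapted and $M_k$ is an Itô integral.

We record two estimates. First, if $w(z)>0$, then $|g(-1,y)-g(-1,z)|\le C_1(1+|y-z|)$ for all $y$. Let $\bar J(x;y,z)$ be the density of $(\pi_{-1},\pi_0)$ given $\pi_t=x$ under $\bar G$, for $t\in(0,1]$. Applying Jensen's inequality to its normalization gives
$$\bar J(x;y,z)\le\mathsf p_1(z-y)\,\mathsf p_t(x-z)\,e^{C_1(1+|y-z|+|x-z|)}\quad\text{if }w(z)>0\text{ or }w(x)>0.\tag{3.1}$$
Second, Lemmas 2.2 and 2.4 give $\sum_k\mathbb E\,\bar G'[(\pi_1-\pi_{-1})^2]\le CT$. Since the path in the slab is a Brownian bridge under $\bar G'$,
$$\sum_k\mathbb E\,\bar G'[(\pi_u-\pi_v)^2]\le C|u-v|\,T\qquad(u,v\in[-1,1]).\tag{3.2}$$

**Step 2: the perturbation is invisible at $\beta$.** By the Chapman–Kolmogorov equation, for every $x$,
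$$\begin{aligned}\langle V,DZ_\beta(1,x)\rangle&=\beta\int_0^1\theta(t)\int_{\mathbb R}K_tf(z)\,Z_\beta(t,z)Z_\beta(t,z;1,x)\,dz\,dt\\&=\beta\Big(\int_0^1\theta\Big)\int_{\mathbb R}f(z)Z_\beta(0,z)Z_\beta(0,z;1,x)\,dz=0 .\end{aligned}$$
Integrating by parts against smooth functions of finitely many values $Z_\beta(1,x_i)$, we obtain
$$\mathbb E[M_k\mid\mathcal O,Z_\beta(1,\cdot)]=0 .$$
Both $F_\beta$ and the variables $M_j$ with $j>k$ are measurable with respect to this conditioning. Hence $\mathbb E[MF_\beta]=0$, and the $M_k$ are centred and orthogonal.

By Jensen's inequality, Lemma 2.2 and (3.1),
$$\mathbb E\int_{\mathbb T}(K_tf)^2\le C_2\,\mathbb E\int_{\mathbb T}w^2\le C_2 .$$
Therefore $\mathbb EM^2\le C_2T/\tau$.

**Step 3: the response at $\beta'$.** The quantity $\int p'(t,x)K'_tf(x)\,dx=G'[f(\pi_0)]$ does not depend on $t$. Since $\int\theta=0$, integration by parts gives
$$\mathbb E[M_kF_{\beta'}]=-\beta'\int_0^1\theta(t)\,\mathbb E\,\mathcal S_k(t)\,dt,\qquad\mathcal S_k(t)=\int_{\mathbb T}p'(t,x)\,(K'_t-K_t)f(x)\,dx.\tag{3.3}$$
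We use the following inequality for probability measures $\mu,\mu'$, obtained from Cauchy–Schwarz and the bound of the squared Hellinger distance by the entropy:
$$\Big|\int h\,d(\mu'-\mu)\Big|^2\le2H(\mu'|\mu)\int h^2\,d(\mu+\mu').\tag{3.4}$$

*Short times, $t\le\tau$.* Apply (3.4) to $K_t(x,\cdot)$ and $K'_t(x,\cdot)$, with $h(z)=f(z)-f(x)$. Given $\mathcal O$, the $L^4$ norm of $h(z)$ is at most $C_2|z-x|$, and $h(z)=0$ unless $w(z)>0$ or $w(x)>0$.

By Lemma 2.2, with (3.1) for the kernel $K_t$ and (3.2) for $K_t'$,
$$\sum_k\mathbb E\int p'(t,x)\int h^2\,d(K_t+K'_t)\,dx\le C_2\,t\,T .$$
The entropies sum to at most $C\delta^2T$, by Lemma 2.4 for a partition containing the times $0$ and $t$ of every slab. By Cauchy–Schwarz,
$$\sum_k\mathbb E|\mathcal S_k(t)|\le C_2\sqrt\tau\,\delta T.\tag{3.5}$$

*Long times, $t\in[1/2,1]$.* Let $J=K^\beta_{t\to-1}$ and $J'=K^{\beta'}_{t\to-1}$. Conditioning on $\pi_{-1}$,
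$$K_tf(x)=\int e_\beta\,dJ,\qquad K'_tf(x)=\int\Big(e_{\beta'}+(\beta'-\beta)\langle w(\pi_0)\rangle_{\beta'}\Big)\,dJ' .$$
Hence
$$\mathcal S_k(t)=(\beta'-\beta)\,G'[w(\pi_0)]+G'\big[(e_{\beta'}-e_\beta)(\pi_{-1},\pi_t)\big]+\int p'(t,x)\int e_\beta\,d(J'-J)\,dx .$$
We apply Lemma 3.2 conditionally on $\mathcal O$. By (3.1), $\iint\bar J(x;y,z)\,\mathsf r(y,x)^2\,dy\,dz\le C_1\varepsilon^{1/2}$ for every $x$. By (3.2), $\sum_k\mathbb E\,\bar G'[\mathsf r^2]\le C\varepsilon^{1/2}T$.

The second term of $\mathcal S_k(t)$ is now bounded using Lemma 2.2 and the estimate on $\partial_\gamma e_\gamma$. The third is bounded using (3.4), Lemma 2.2 and Lemma 2.4, exactly as for short times. Together,
$$\sum_k\mathbb E\Big|\mathcal S_k(t)-(\beta'-\beta)\,G'[w(\pi_0)]\Big|\le C_1\varepsilon^{1/4}\delta T.\tag{3.6}$$

**Step 4: conclusion.** By (3.3), (3.5) and (3.6),
$$\frac{\mathbb E[MF_{\beta'}]}{\beta'(\beta'-\beta)}\ge\sum_k\mathbb E\,G'[w(\pi_0)]-\big(C_1\varepsilon^{1/4}+C_2\sqrt\tau\big)T .$$
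We have $w(z)\ge\frac12\bar G\big(\pi_{-1}\in\mathcal R_A(-1),\ d(\pi_{-1},z)\le A/2\big)$. Using Lemma 2.2 in both directions,
$$\begin{aligned}\mathbb E\,G'[w(\pi_0)]\ge{}&c\,\mathbb E\,G\otimes G'\big(d(\pi_{-1},\pi'_{-1})\le r\big)\\&-C\,\mathbb E\,G\big(\pi_{-1}\notin\mathcal R_A(-1)\big)-C\,\mathbb E\,\bar G'\big(|\pi_0-\pi_{-1}|>A/2-r\big),\end{aligned}$$
where $c$ and $C$ do not depend on $A$. By Lemma 2.3 and (3.2), the sum over $k$ of the last two terms is an arbitrarily small multiple of $T$ when $A$ is large. Choosing $A$, then $\varepsilon$, then $\tau$ completes the proof. ∎

## 4. Temperature susceptibility

### 4.1 A first formula and the lower bound

The map $\beta\mapsto F_\beta$ is continuously differentiable in $L^2(\mathbb P)$. Since $1-\mathbf C$ is half the squared distance between the standardized free energies,
$$\kappa(\beta)=\frac{\min_{a\in\mathbb R}\operatorname{Var}(\partial_\beta F_\beta-aF_\beta)}{2\operatorname{Var}F_\beta},\tag{4.1}$$
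which is the formula of [BPZ].

Apply Proposition 3.1 with $r=1$ and $\eta$ small, and let $\beta'\to\beta$. Lemma 2.3 gives $\mathbb E[M\,\partial_\beta F_\beta]\ge cT$. Since $M$ is centred and orthogonal to $F_\beta$, and $\mathbb EM^2\le CT$,
$$\min_a\operatorname{Var}(\partial_\beta F_\beta-aF_\beta)\ge cT.\tag{4.2}$$
The rest of this section proves the following bound.

**Proposition 4.1.** $\operatorname{Var}(\partial_\beta F_\beta)\le CT\log L$.

*Proof of Theorem 1.2.* The bounds on the energy and on $\kappa$ follow from (4.1), (4.2), Proposition 4.1 and Lemma 2.1. Integrating Proposition 4.1 in $\beta$ gives $\operatorname{Var}(F_\beta-F_{\beta'})\le C\delta^2T\log L$. Finally,
$$1-\mathbf C(\beta,\beta')\le\frac{\operatorname{Var}(F_\beta-F_{\beta'})}{2(\operatorname{Var}F_\beta\operatorname{Var}F_{\beta'})^{1/2}}\le C\delta^2\sqrt L\log L.\qquad∎$$

### 4.2 Some tools for the proof

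From now on $\beta$ is fixed, and $\langle u,v\rangle=\int_{\mathbb T}uv$. Call $a=a(g,\tilde g)$ a *cylinder field* if it satisfies two conditions:

- it is a smooth function of finitely many nonzero Fourier modes, with derivatives of at most exponential growth;
- its values lie in a finite-dimensional space of mean-zero trigonometric polynomials.

Let $\operatorname{div}_ga$ be its divergence in the variable $g$ for the $L^2(\mathbb T)$ structure, and set
$$\partial_g^*a=\langle-\Delta g,a\rangle-\operatorname{div}_ga .$$
Define $\partial^*_{\tilde g}$ in the same way. Evaluating $a$ along $(g(t),\tilde g(t))$, let $\check{\mathbf I}(a)$ be its backward Itô integral against $\check\xi$, and $\hat{\mathbf I}(a)$ its forward Itô integral against $\hat\xi$. By (F2) and (F4), both are centred with variance $T\,\mathbb E\|a\|^2_{L^2(\mathbb T)}$.

**Lemma 4.2.** *For every cylinder field $a$,*
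$$\int_0^T\partial_g^*a\,dt=\mathbf I(a)+\check{\mathbf I}(a),\qquad\int_0^T\partial_{\tilde g}^*a\,dt=\mathbf I(a)+\hat{\mathbf I}(a).$$

*Proof.* On each interval $I=[s,t]$ of a partition, put $a^\flat=a(g(s),\tilde g(t))$. By the definition of $\check\xi$,
$$\int_I\langle-\Delta g,a^\flat\rangle=\langle a^\flat,\xi(I)\rangle+\langle a(t),\check\xi(I)\rangle+\langle a^\flat-a(t),\check\xi(I)\rangle .$$
The first term on the right equals $\mathbf I(a^\flat\mathbf 1_I)$, because $a^\flat$ does not depend on the noise in $I$. As the mesh tends to zero, the second terms sum to $\check{\mathbf I}(a)$. By (F4), each nonzero mode of $g(s)-g(t)$ equals that of $\check\xi(I)$ up to $O(|I|^{2/3})$ in every $L^q$. So the third terms sum to $\int_0^T\operatorname{div}_ga\,dt$.

These limits hold in $L^2$, and $\mathbf I$ is a closed operator. This proves the first identity, and the second is symmetric. ∎

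We also need to write quadratic forms as divergences. Let $e_k(x)=L^{-1/2}e^{ikx}$ and $u=\sum u_ke_k$. Let $\mathsf k(k,l)$ be a real, symmetric, even symbol with finite support. With sums over $k,l\ne0$, define
$$\mathsf k[u](x)=-\sum\mathsf k(k,l)\,kl\,u_ku_l\,e_k(x)e_l(x),\qquad\alpha_x=-\sum\mathsf k(k,l)\frac{2kl}{k^2+l^2}\,u_l\,e_l(x)e_k(x)\,e_{-k}.$$
Symmetrizing in $(k,l)$ shows that $\langle-\Delta u,\alpha_x\rangle=\mathsf k[u](x)$. Moreover, $\operatorname{div}_u\alpha_x$ is a deterministic constant, independent of $x$.

For a function $\omega$, put $a[\omega]=\int_{\mathbb T}\omega(x)\alpha_x\,dx$. Its coefficient on $e_{-k}$ is
$$-L^{-1/2}\sum_l\mathsf k(k,l)\frac{2kl}{k^2+l^2}\,u_l\,\omega_{-k-l}.\tag{4.3}$$

### 4.3 Proof of Proposition 4.1

Set $R=g+\tilde g$ and $W=g-\tilde g$. At each fixed time their increments are independent, by (F2). Let $\Pi u=u_N$, and define
$$p_N=\frac{e^{\beta R_N}}{\int_{\mathbb T}e^{\beta R_N}},\qquad\Phi_N=\langle p_N,W_N\rangle,\qquad p_N^\sharp=\beta p_N(W_N-\Phi_N),$$
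$$\mathcal E_N=-\frac12\int_0^T\langle p_N,\Delta R_N\rangle\,dt=\frac\beta2\int_0^T\langle p_N,(\nabla R_N)^2\rangle\,dt .$$
As $N\to\infty$, $p_N\to p_\beta$ in $L^2(\mathbb P\times\mathbb T)$.

A *test variable* is a centred smooth function, with bounded derivatives, of finitely many linear functionals of $(\xi,B,\tilde B)$. Write $Y_N\approx Y_N'$ if, for every test variable $X$,
$$\limsup_{N\to\infty}\big|\mathbb E[X(Y_N-Y_N')]\big|\le C\sqrt{T\log L}\,\|X\|_2 .$$
Test variables are dense among centred variables, so it suffices to prove $\partial_\beta F_\beta\approx0$.

**Step 1: $\mathcal E_N\approx\partial_\beta F_\beta$.** Take $a=\Pi p_N-1/L$. Then
$$\operatorname{div}_ga=\operatorname{div}_{\tilde g}a=\text{const}-\beta\|a\|^2_{L^2(\mathbb T)} .$$
Adding the two identities of Lemma 4.2,
$$\mathcal E_N=\mathbf I(a)-\beta\int_0^T\|a\|^2_{L^2(\mathbb T)}\,dt+\tfrac12\big(\check{\mathbf I}(a)+\hat{\mathbf I}(a)\big)+\text{const}.$$
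By (F3), the two Itô integrals have variance at most $CT$ for large $N$. Also $\mathbb E[X\mathbf I(a)]=\mathbb E\langle DX,a\rangle$ converges to $\mathbb E[X\mathbf I(p_\beta-1/L)]$.

Now compare with (2.1). The missing terms are $\mathbf I(1/L)$, of variance $T/L$, and the boundary term, of variance at most $CL$.

**Step 2: $\int_0^T\langle p_N,(\nabla W_N)^2\rangle\,dt\approx0$.** Take $u=W$, $\mathsf k=\mathbf 1_{\{|k|,|l|\le N\}}$ and $a=a[p_N]$. The operator $\operatorname{div}_g-\operatorname{div}_{\tilde g}$ differentiates in $W$ at fixed $R$, so it does not act on $p_N$. Subtracting the two identities of Lemma 4.2,
$$\int_0^T\langle p_N,(\nabla W_N)^2\rangle\,dt=\check{\mathbf I}(a)-\hat{\mathbf I}(a)+\text{const}.$$
The modes $W_l$ are orthogonal, have variance $2/l^2$, and are independent of $p_N$. By (4.3),
$$\mathbb E\|a\|^2_{L^2(\mathbb T)}\le\frac8L\sum_{k,l\ne0}\frac{\mathbb E|(p_N)_{k+l}|^2}{k^2+l^2}\le C\sum_{m\in\frac{2\pi}L\mathbb Z}\frac{\mathbb E|(p_N)_m|^2}{|m|+1/L}.$$
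Since $|(p_N)_m|^2\le1/L$, the frequencies $|m|\le1$ contribute at most $C\log L$. The others contribute at most $C\,\mathbb E\int p_N^2$, which is bounded for large $N$ by (F3).

**Step 3: the virial identity.** By (F4), up to deterministic constants and in the limit $N'\to\infty$,
$$\begin{aligned}\partial_tR&=\tfrac12\Delta W+\tfrac\beta2\big((\nabla g_{N'})^2-(\nabla\tilde g_{N'})^2\big),\\ \partial_tW&=\tfrac12\Delta R+\tfrac\beta2\big((\nabla g_{N'})^2+(\nabla\tilde g_{N'})^2\big)+2\xi .\end{aligned}$$
The noise cancels in the first equation. So $R_N$ is $2/3$-Hölder in time, while $W_N$ is Hölder of every order below $1/2$. As $\Phi_N$ is linear in $W_N$, the chain rule for Young integrals applies:
$$d\Phi_N=\langle\Pi p_N,dW\rangle+\langle\Pi p_N^\sharp,dR\rangle .$$
For $N'\ge2N$, put $\mathcal Ku=\Pi[(\nabla u_{N'})^2]-(\nabla u_N)^2$. Leaving aside the terms containing $\mathcal K$, there are four contributions.

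1. The term $\frac12\Delta R$ in $dW$ gives $-\mathcal E_N$.
2. Since $(\nabla g_N)^2+(\nabla\tilde g_N)^2=\frac12\big((\nabla R_N)^2+(\nabla W_N)^2\big)$, the quadratic term in $dW$ gives $\frac12\mathcal E_N+\frac\beta4\int\langle p_N,(\nabla W_N)^2\rangle\,dt$.
3. On nonzero frequencies, $2\xi=-\Delta R-\check\xi-\hat\xi$. With $a$ as in Step 1, the noise therefore gives $2\mathcal E_N-\check{\mathbf I}(a)-\hat{\mathbf I}(a)+2\mathbf I(1/L)$. The Young and Itô integrals agree because $a$ is $2/3$-Hölder.
4. Since $\nabla p_N^\sharp=\beta p_N^\sharp\nabla R_N+\beta p_N\nabla W_N$, the integrand coming from $dR$ is
$$\tfrac12\langle p_N^\sharp,\Delta W_N\rangle+\tfrac\beta2\langle p_N^\sharp,\nabla R_N\nabla W_N\rangle=-\tfrac\beta2\langle p_N,(\nabla W_N)^2\rangle .$$

Adding them, and using $-1+\frac12+2=\frac32$, we obtain
$$\begin{aligned}\Phi_N(T)-\Phi_N(0)={}&\frac32\,\mathcal E_N-\frac\beta4\int_0^T\langle p_N,(\nabla W_N)^2\rangle\,dt-\check{\mathbf I}(a)-\hat{\mathbf I}(a)+2\mathbf I(1/L)+\text{const}\\&+\frac\beta2\lim_{N'\to\infty}\int_0^T\Big(\langle p_N+p_N^\sharp,\mathcal Kg\rangle+\langle p_N-p_N^\sharp,\mathcal K\tilde g\rangle-\text{const}\Big)\,dt,\end{aligned}\tag{4.4}$$
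with convergence in $L^2$. The last line involves only high frequencies, and the following lemma, proved in Appendix B, shows that it is negligible.

**Lemma 4.3.** *Fix $L$ and $T$. For $\omega\in\{p_N,p_N^\sharp\}$, $u\in\{g,\tilde g\}$ and every test variable $X$,*
$$\lim_{N\to\infty}\ \sup_{N'\ge2N}\Big|\mathbb E\Big[X\int_0^T\langle\omega,\mathcal Ku\rangle\,dt\Big]\Big|=0 .$$

**Step 4: conclusion.** The spatial oscillations of $g$, $\tilde g$ and their projections have $L^2$ norm at most $C\sqrt L$. Up to such errors and constants, $\Phi_N(T)$ equals $F_\beta/\beta$ and $\Phi_N(0)$ equals $-F_\beta/\beta$. So (4.4), Steps 1 and 2 and Lemma 4.3 give
$$\frac2\beta F_\beta\approx\frac32\,\partial_\beta F_\beta .$$
Since $\operatorname{Var}F_\beta\le CT$ by Lemma 2.1, we conclude that $\partial_\beta F_\beta\approx0$. ∎

**Remark 4.4.** The ratio $4/(3\beta)$ in the last identity agrees with the KPZ scaling $\beta^{4/3}T^{1/3}$ of the free energy fluctuations on the line. The proof uses only that the coefficient of $\mathcal E_N$ in (4.4) is nonzero.

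## Appendix A. Proof of Lemma 3.2

Write $e_\gamma=\mathcal N_\gamma/\bar Z_\gamma(-1,y;t,x)$, where
$$\mathcal N_\gamma=\int_{\mathbb R}(\zeta(z)-\gamma)U(z)\,dz,\qquad U(z)=\mathsf b(z)w(z)\,\bar Z_\gamma(-1,y;0,z)\,\bar Z_\gamma(0,z;t,x).$$
It suffices to show that $\|\mathcal N_\gamma\|_2\le C\mathsf r$ on every bounded set of complex $\gamma$. Indeed, the coefficient of $\gamma^n$ in $\mathcal N_\gamma$ lies in the chaoses of order at most $n+1$. Cauchy's estimates and hypercontractivity then bound $\mathcal N_\gamma$ and $\partial_\gamma\mathcal N_\gamma$ by $C\mathsf r$ in every $L^q$. The denominator is handled by (F1).

Let $\varphi_z$ be the periodization of $\varphi(s,\cdot-z)$, so that $\zeta(z)=\mathbf I(\varphi_z)$. The product rule gives
$$\mathcal N_\gamma=\mathbf I\Big(\int\varphi_zU(z)\,dz\Big)+\int\big(\langle\varphi_z,DU(z)\rangle-\gamma U(z)\big)\,dz .$$

*The Skorokhod integral.* Since $\int\phi=0$, its integrand at $(s,a)$ equals
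$$\sum_n\int\varphi(s,a')\big(U(a+nL-a')-U(a+nL)\big)\,da' .$$
Let $z_*$ be the mean of $\mathsf b$. By (F1), including shear invariance,
$$\|U(z-a')-U(z)\|_{\mathbb D^{1,2}}\le C\varepsilon^{1/4}e^{-|z-z_*|}\qquad\text{for }|a'|\le\varepsilon .$$
Now $\int|\varphi(s,a')|\,da'\le C/\varepsilon$, and $s$ ranges over an interval of length $\varepsilon^2$. So the integrand has norm at most $C\varepsilon^{1/4}$ in $\mathbb D^{1,2}(L^2)$. The Skorokhod integral therefore has $L^2$ norm at most $C\varepsilon^{1/4}$.

*The second term.* Only the first kernel in $U$ depends on the noise before time $0$. Let $\mathsf b_s$ be the Gaussian density with mean $m_s=z+|s|(y-z)$ and variance $|s|(1-|s|)$. Then
$$\langle\varphi_z,D\bar Z_\gamma(-1,y;0,z)\rangle=\gamma\int_{-\varepsilon^2}^0\!\int_{\mathbb R}\varphi_z(s,a)\,\mathsf b_s(a)\,\bar Z_\gamma(-1,y;s,a)\,\bar Z_\gamma(s,a;0,z)\,da\,ds .$$
By (F1), after a shear making $y=z$, the product of the two kernels differs from $\bar Z_\gamma(-1,y;0,z)$ by at most $C(|s|^{1/8}+|a-m_s|^{1/4})$ in $L^2$. Since $|\varphi_z|\le C\varepsilon^{-2}$, replacing the product by this single kernel costs $C\varepsilon^{1/4}$.

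The total variation distance between $\mathsf b_s$ and $\mathsf p_{|s|}(\cdot-z)$ is at most $C(\varepsilon^2+1\wedge\varepsilon|z-y|)$. By the normalization of $\phi$, we have $\iint\varphi_z\,\mathsf p_{|s|}(\cdot-z)=1+O(\varepsilon^2)$, the error coming from the periodic copies. Hence
$$\|\langle\varphi_z,DU(z)\rangle-\gamma U(z)\|_2\le C\,\mathsf b(z)w(z)\big(\varepsilon^{1/4}+1\wedge\varepsilon|z-y|\big).$$
Integrating in $z$ completes the proof. ∎

## Appendix B. Proof of Lemma 4.3

The computation is related to the one that produces the additive constant in the Cole–Hopf transform in [FQ, GP]. Constants may depend on $L$ and $T$. By symmetry, take $u=g$. Then $\mathcal Kg=\mathsf k[g]$, with
$$\mathsf k(k,l)=\mathbf 1_{\{|k+l|\le N\}}\mathbf 1_{\{|k|,|l|\le N'\}}-\mathbf 1_{\{|k|,|l|\le N\}} .$$
This symbol vanishes unless $|k|+|l|>N$.

Let $\omega$ be the probability density proportional to $\exp(\gamma g_N+\tilde\gamma\tilde g_N)$, where $\gamma=\beta(1+s)$ and $\tilde\gamma=\beta(1-s)$. At $s=0$ we have $\omega=p_N$ and $\partial_s\omega=p_N^\sharp$. The derivative of $\omega$ in $g$ in a direction $v$ is $\gamma\omega\,(\Pi v-\langle\omega,\Pi v\rangle)$. With $a=a[\omega]$, this gives
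$$\langle\omega,\mathcal Kg\rangle=\partial_g^*a+\text{const}+\gamma\int_{\mathbb T}\omega(x)(\Pi\alpha_x)(x)\,dx-\gamma\langle\Pi\omega,a\rangle .$$
The integral equals $\langle-\Delta g,\mu\omega\rangle$, where $\mu$ is the even Fourier multiplier
$$\mu(l)=-\frac1{Ll^2}\sum_{0<|k|\le N}\mathsf k(k,l)\frac{2kl}{k^2+l^2},\qquad\mu(0)=0 .$$
We claim that $|\mu|\le C/N$. For $|l|\le N$, the sum has $O(|l|)$ nonzero terms, each of size $O(|l|/N)$. For $N<|l|\le2N$, it has $O(N)$ bounded terms. For $|l|>2N$, it vanishes.

Next, $\operatorname{div}_g(\mu\omega)=\text{const}-\gamma\langle\Pi\omega,\mu\omega\rangle$. Setting $\mathcal A=a[\omega]+\gamma\mu\omega$, we obtain the exact identity
$$\langle\omega,\mathcal Kg\rangle=\partial_g^*\mathcal A-\gamma\langle\Pi\omega,\mathcal A\rangle+c(s,N,N'),\tag{B.1}$$
with $c(s,N,N')$ deterministic.

By (4.3) and Cauchy–Schwarz, the squared modulus of the coefficient of $a[\omega]$ on $e_{-k}$ is at most
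$$C\|\omega\|_{H^{1/4}}^2\sum_l\frac{|lg_l|^2}{(1+|k+l|)^{1/2}\,(|k|+|l|+N)^2}.$$
The variables $lg_l$ are standard complex Gaussians. At $s=0$, the $H^{1/4}$ norms of $\omega$ and $\partial_s\omega$ have moments of all orders bounded in $N$, because the $C^{1/3}$ norms of the centred fields $g_N,\tilde g_N$ have uniform Gaussian tails.

The expectation of the last display is thus at most $C(|k|+N)^{-3/2}$, and the same holds with $\partial_s\omega$ in place of $\omega$. Summing over $k$, at $s=0$ and uniformly in $N'$,
$$\mathbb E\|\mathcal A\|^2_{L^2(\mathbb T)}+\mathbb E\|\partial_s\mathcal A\|^2_{L^2(\mathbb T)}\le CN^{-1/2}.$$
By Lemma 4.2,
$$\mathbb E\Big[X\int_0^T\partial_g^*\mathcal A\,dt\Big]=\mathbb E\langle DX,\mathcal A\rangle+\mathbb E[X\check{\mathbf I}(\mathcal A)]=O(N^{-1/4}),$$
and likewise for $\partial_s\mathcal A$. The second term of (B.1) and its $s$-derivative contribute $O(N^{-1/4})$ by Hölder's inequality. The constants do not contribute, since $X$ is centred.

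Evaluating (B.1) and its $s$-derivative at $s=0$ proves the lemma for $p_N$ and $p_N^\sharp$. ∎
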